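\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conjecture}[thm]{Conjecture}
\newcommand{\HH}{\mathbb{H}}

\begin{document}
\title{Harmonic projections to arbitrary convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the nearest-point retraction to any non-empty closed convex subset of a pinched Hadamard manifold is at a bounded distance from a harmonic map. To\v{s}i\'c proved this for convex hulls of boundary sets of small dimension, and for sufficiently large convex sets. Our proof consists of two applications of the maximum principle. A third application shows that a quasi-isometric embedding of the hyperbolic plane has a harmonic coarse left inverse, which To\v{s}i\'c proved in hyperbolic spaces and conjectured in pinched curvature.
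\end{abstract}
\maketitle

\section{Introduction}
A question of Yau \cite{yau} about holomorphic functions on negatively curved K\"ahler manifolds led To\v{s}i\'c \cite{tosic} to look for harmonic maps from pinched Hadamard manifolds to the hyperbolic plane $\HH^2$. Here a Hadamard manifold is called pinched if its sectional curvatures lie in a compact subinterval of $(-\infty,0)$. He proposed the following.

\begin{conjecture}[{\cite[Conjecture 1.2]{tosic}}]\label{conj}
For every quasi-isometric embedding $\iota$ of $\HH^2$ in a pinched Hadamard manifold $M$, there is a harmonic map $h:M\to\HH^2$ such that $h\circ\iota$ is at a bounded distance from the identity.
\end{conjecture}

The case $M=\HH^n$ is \cite[Theorem 1.3]{tosic}. For $n=2$ it is the existence part of the Schoen conjecture, proved by Markovi\'c \cite{markovic} and extended to pinched curvature by Benoist and Hulin \cite{bh}. We give a short proof for all $n$, which for $n\geq3$ also works in variable curvature.

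\begin{thm}\label{thm:plane}
Let $M$ be $\HH^2$ or a pinched Hadamard manifold of dimension at least $3$. For every quasi-isometric embedding $\iota:\HH^2\to M$ there is a harmonic map $h:M\to\HH^2$ with
\[
\sup_{q\in\HH^2}d\bigl(q,h(\iota(q))\bigr)<\infty .
\]
\end{thm}

Together with \cite{bh} for surfaces of variable curvature, this settles Conjecture \ref{conj}; see Remark \ref{rem:surfaces}.

The other two main results of \cite{tosic} give a harmonic map at a bounded distance from the nearest-point retraction to the convex hull of a set $S\subseteq\partial_\infty M$. They assume that the invariant upper Minkowski dimension of $S$ is less than $n-1$ when $M=\HH^n$, and less than $\frac{n-1}2$ when $M$ is a pinched Hadamard $n$-manifold whose isometry group has cobounded orbits. The sequel \cite{tosic2} treats convex sets that are large in a uniform sense, by a generalization of the interior estimate of \cite{bh}. None of these hypotheses is needed.

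\begin{thm}\label{thm:retraction}
Let $K$ be a non-empty closed convex subset of a pinched Hadamard manifold $M$, with nearest-point retraction $r:M\to K$. There is a harmonic map $h:M\to M$ with
\[
\sup_{x\in M}d(h(x),r(x))\leq C,
\]
where $C$ depends only on the dimension and the curvature bounds of $M$.
\end{thm}

Taking for $K$ the closed convex hull of $S$ gives \cite[Theorems 1.4 and 1.5]{tosic}.

\subsection{Outline}
Both theorems concern a map $f=g\circ r$, where $g$ is a Lipschitz map defined on a convex set $K$. As in \cite{bh,tosic}, we take the harmonic map $h$ that agrees with $f$ on the boundary of a ball, and we bound $D=\max d(h,f)$ independently of the ball.
\begin{enumerate}
\item Far from $K$, the map $f$ is nearly constant on unit balls (\S\ref{sec:osc}). We deduce that $d(h,f)\leq(1-\varepsilon)D+O(1)$ outside a fixed neighborhood of $K$. This is Proposition \ref{prop:far}, the main step.
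\item On that neighborhood, $r$ is at a bounded distance from the identity, which is itself harmonic. So when $f=r$ the maximum principle gives $D\leq(1-\varepsilon)D+O(1)$. This proves Theorem \ref{thm:retraction} (\S\ref{subsec:retraction}).
\item For general $g$, the first step implies that a large $D$ can only be attained deep inside $K$ (Proposition \ref{prop:deep}). In Theorem \ref{thm:plane} with $\dim M\geq3$, the Borsuk--Ulam theorem shows that $K$ has no deep points. For $M=\HH^2$ we finish by averaging over a circle (\S\ref{subsec:plane}).
\end{enumerate}
The smoothing of $r$, the Green's function and heat kernel bounds, the volume estimate for convex hulls and the dimension bound for quasicircles used in \cite{tosic} all disappear. We do not use the interior estimates of \cite{bh,tosic2} either.

Several ideas are borrowed. Combining the exponential contraction of $r$ with a barrier that depends on the distance from $K$ is the method of \cite[\S3.2, \S4.2]{tosic}, and the regions near $K$ and far from $K$ are treated separately in both \cite{tosic} and \cite{tosic2}. Absorbing an exponentially small oscillation by an exponential barrier goes back to Anderson and Schoen \cite{as}. The use of the subharmonic function $d(h(\cdot),f(x))$ at a maximum point $x$ comes from Benoist and Hulin \cite{bh}, and the barrier in Proposition \ref{prop:deep} is that of Hopf's lemma. The averaged inequality used for $M=\HH^2$ is a form of the stability condition of Riestenberg and Smillie \cite{rs}, on which the proof of Markovi\'c's theorem by Martin and Yao \cite{my} also rests. What we add is the direct proof of the gain $1-\varepsilon$ in step (1), and its use in steps (2) and (3).

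\section{Preliminaries and notation}
Throughout, $M$ is a pinched Hadamard manifold of dimension $n\geq2$, and $N$ is a pinched Hadamard manifold. Scaling a metric by a constant preserves harmonicity, so we assume that the curvatures of $M$ lie in $[-b^2,-1]$. We write $d$ for distance, $d_p=d(p,\cdot)$, $[x,y]$ for the geodesic segment, and $B(x,R)$, $\overline B(x,R)$ for the open and closed balls.

Set $k=nb\coth b$. The Laplacian comparison theorem states that
\[
(n-1)\coth d_p\leq\Delta d_p\leq(n-1)b\coth(bd_p)
\]
on $M\setminus\{p\}$. Consequently
\begin{equation}\label{eq:lap}
\Delta d_p\geq1\ \text{ if }d_p>0,\qquad
\Delta d_p\leq k\ \text{ if }d_p\geq1,\qquad
\Delta (d_p^2)\leq2k\ \text{ if }d_p\leq1 .
\end{equation}

\subsection{Harmonic maps}
A continuous function is subharmonic if its distributional Laplacian is non-negative. We use three classical facts.
\begin{enumerate}
\item[(H1)] If $h$ is harmonic and $\varphi\geq0$ is a convex function on its target, smooth where positive, then $\varphi\circ h$ is subharmonic, by the chain rule. In particular, since $d$ is convex on $N\times N$, the distance between two harmonic maps to $N$ is subharmonic \cite{sy}.
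\item[(H2)] If $\Omega\subset M$ is an open ball, every Lipschitz map $\partial\Omega\to N$ extends to a continuous map $\overline\Omega\to N$ that is harmonic on $\Omega$. This is due to Hamilton \cite{hamilton} for smooth data and to Korevaar and Schoen \cite{ks}; see \cite[\S1.5]{bh-bounded} for this formulation.
\item[(H3)] A locally uniformly bounded sequence of harmonic maps to $N$, defined on balls that exhaust $M$, has a subsequence that converges locally uniformly to a harmonic map $M\to N$. This follows from Cheng's gradient estimate \cite{cheng} and elliptic regularity.
\end{enumerate}

\subsection{Convex sets and quasigeodesics}
We let $K\subseteq M$ be a non-empty closed convex set, $r:M\to K$ the nearest-point retraction, and $\rho=d(\cdot,K)$. The map $r$ is $1$-Lipschitz, and
\begin{equation}\label{eq:obtuse}
\angle_{r(x)}(x,q)\geq\pi/2\qquad\text{for }x\notin K,\ q\in K\setminus\{r(x)\};
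\end{equation}
see \cite[II.2.4]{bridson}. It follows that $r$ is constant on the ray from $r(x)$ through $x$, so that $\rho$ grows at unit speed along this ray.

Two more standard facts are needed for Theorem \ref{thm:plane} only.
\begin{enumerate}
\item[(G1)] (Morse lemma \cite[III.H.1.7]{bridson}.) In a Hadamard manifold of curvature at most $-1$, the Hausdorff distance between a quasigeodesic segment and the geodesic with the same endpoints is bounded in terms of the quasigeodesic constants.
\item[(G2)] (Anderson, Bowditch \cite[Proposition 2.5.4]{bowditch}.) If all geodesic segments with endpoints in $Q\subseteq M$ lie within a fixed distance of $Q$, then the closed convex hull of $Q$ lies within a bounded distance of $Q$.
\end{enumerate}

\section{Oscillation of the nearest-point retraction}\label{sec:osc}
The following contraction property is well known; compare \cite[\S3.2]{tosic}.

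\begin{lm}\label{lm:osc}
If $\rho(x)\geq3$ and $d(x,y)\leq1$, then $d(r(x),r(y))\leq10e^{-\rho(x)}$.
\end{lm}
\begin{proof}
Put $t=\rho(x)$, $p=r(x)$, $q=r(y)$, and assume that $\ell=d(p,q)>0$. Let $\alpha=\angle_p(x,y)$, $\beta=\angle_p(y,q)$ and $c=d(y,p)$. Apply the comparison form of the hyperbolic law of cosines to the triangle $pqy$, first at $q$, where the angle is at least $\pi/2$, and then at $p$:
\[
\frac{\cosh c}{\cosh\ell}\geq\cosh d(y,q)\geq\cosh c\cosh\ell-\sinh c\sinh\ell\cos\beta .
\]
Hence $\cos\beta\geq\coth c\tanh\ell\geq\tanh\ell$. The segment $[x,y]$ has length at most $1$ and avoids $B(p,t-1)$, so $\alpha\leq1/\sinh(t-1)$ by Rauch comparison. By \eqref{eq:obtuse} we have $\beta\geq\pi/2-\alpha$. Therefore
\[
\tanh\ell\leq\sin\alpha\leq1/\sinh(t-1)\leq6e^{-t}<\tfrac13,
\]
and $\ell\leq\frac98\tanh\ell\leq10e^{-t}$.
\end{proof}

\section{Reduction to an estimate on balls}\label{sec:balls}
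Let $g:K\to N$ be $\lambda$-Lipschitz, with $\lambda\geq1$, and let $f=g\circ r$, which is also $\lambda$-Lipschitz. Given an open ball $\Omega\subset M$, (H2) provides a continuous map $h:M\to N$ that is harmonic on $\Omega$ and equal to $f$ outside $\Omega$. Set
\[
u(y)=d(h(y),f(y)),\qquad D=\max_M u .
\]
If $D\leq C$ for all $\Omega$, then by (H3) there is a harmonic map $M\to N$ within distance $C$ of $f$. Our task is therefore to bound $D$.

\subsection{The estimate far from the convex set}
\begin{prop}\label{prop:far}
There are $T>0$ and $\varepsilon\in(0,1)$, depending only on $n$ and $b$, such that
\[
u(y)\leq(1-\varepsilon)D+\lambda\qquad\text{whenever }\rho(y)\geq T .
\]
\end{prop}
\begin{proof}
We may assume that $D>\lambda$. Fix $t_0\geq3$ with $15e^{-t_0/2}<\frac1{16k}$. We will show that
\begin{equation}\label{eq:w}
w:=u-De^{-\rho/2}\leq(1-e^{-t_0/2})D+\lambda\qquad\text{on }M.
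\end{equation}
The proposition then follows with $T=t_0+1$ and $\varepsilon=e^{-t_0/2}-e^{-T/2}$.

Suppose that \eqref{eq:w} fails. Since $w<0$ outside $\Omega$, the function $w$ attains its maximum at a point $x\in\Omega$. We have $w(x)>\lambda$, and $t:=\rho(x)>t_0$ because $u\leq D$. Let $p=r(x)$ and $B=B(x,1)$, and consider
\[
v(y)=d(h(y),f(x))-De^{-d_p(y)/2}-\frac{De^{-t/2}}{16k}\,d_x(y)^2 .
\]
Then $v(x)=w(x)$. On $B$ we have $0<d_p\leq t+1$, so \eqref{eq:lap} gives
\[
-\Delta e^{-d_p/2}=\Bigl(\frac12\Delta d_p-\frac14\Bigr)e^{-d_p/2}\geq\frac{e^{-t/2}}8\geq\frac{e^{-t/2}}{16k}\,\Delta(d_x^2).
\]
With (H1), this shows that $v$ is subharmonic on $B\cap\Omega$. We now check that $v<v(x)$ on the boundary of $B\cap\Omega$, contrary to the maximum principle.

If $y\in\overline B\cap\partial\Omega$, then $v(y)\leq d(f(y),f(x))\leq\lambda<v(x)$.

If $y\in\partial B$, then $\ell:=d(r(y),p)\leq10e^{-t}$ by Lemma \ref{lm:osc}. Moreover
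\[
d(h(y),f(x))\leq u(y)+\lambda\ell,\qquad d_p(y)\leq\rho(y)+\ell,
\]
and the second inequality implies $e^{-d_p(y)/2}\geq e^{-\rho(y)/2}-\ell/2$. Since $\lambda<D$,
\begin{align*}
v(y)&\leq w(y)+\frac32D\ell-\frac{De^{-t/2}}{16k}\\
&\leq w(x)+De^{-t/2}\Bigl(15e^{-t/2}-\frac1{16k}\Bigr)<v(x).\qedhere
\end{align*}
\end{proof}

\subsection{Locating the maximum}
The next proposition is not needed for Theorem \ref{thm:retraction}.

\begin{prop}\label{prop:deep}
For each $L>0$ there is $D_0=D_0(n,b,\lambda,L)$ such that if $u(x)=D>D_0$, then $\overline B(x,L)\subseteq K\cap\Omega$.
\end{prop}
\begin{proof}
Suppose that $u(x)=D$ and that some $y\in\overline B(x,L)$ is not in $K\cap\Omega$. Move from $y$ a distance $T+1$, directly away from $r(y)$ if $y\notin K$, and directly away from the center of $\Omega$ otherwise. We reach a point $z$ with $d(x,z)\leq R:=L+T+1$, such that $\overline B(z,1)$ lies in $\{\rho\geq T\}$ or in $M\setminus\Omega$. By Proposition \ref{prop:far},
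\begin{equation}\label{eq:E}
u\leq(1-\varepsilon)D+\lambda\qquad\text{on }E:=\overline B(z,1)\cup(M\setminus\Omega).
\end{equation}
Let $B=B(z,R+1)$, and set
\[
\psi=e^{-kd_z}-e^{-k(R+1)},\qquad v=d(h(\cdot),f(x))+\varepsilon D\psi .
\]
Outside $E$ we have $\Delta\psi=k(k-\Delta d_z)e^{-kd_z}\geq0$ by \eqref{eq:lap}, so $v$ is subharmonic on $B\setminus E$. On $\overline B$ we have $v\leq u+\varepsilon D\psi+\lambda(2R+1)$. Hence $v\leq D+\lambda(2R+2)$ holds on $\partial B$, where $\psi=0$, and on $\overline B\cap E$, by \eqref{eq:E} and $\psi\leq1$. By the maximum principle it holds on all of $B$. Evaluating at $x$ gives
\[
\varepsilon D\bigl(e^{-kR}-e^{-k(R+1)}\bigr)\leq\lambda(2R+2),
\]
which bounds $D$ in terms of $n,b,\lambda$ and $L$.
\end{proof}

\section{Proof of the main results}
\subsection{Proof of Theorem \ref{thm:retraction}}\label{subsec:retraction}
In \S\ref{sec:balls}, take $N=M$ and let $g$ be the inclusion, so that $f=r$ and $\lambda=1$. By Proposition \ref{prop:far}, we have $u\leq(1-\varepsilon)D+1$ outside the bounded open set $U=\Omega\cap\{\rho<T\}$, and in particular on $\partial U$.

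The identity of $M$ is harmonic, so by (H1) the function $y\mapsto d(h(y),y)$ is subharmonic on $U$. On $\overline U$ it differs from $u(y)$ by at most $d(y,r(y))\leq T$. The maximum principle therefore gives $u\leq(1-\varepsilon)D+1+2T$ on $U$, and so on all of $M$. Thus
\[
D\leq\frac{1+2T}{\varepsilon}
\]
for every ball $\Omega$, and the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm:plane}}\label{subsec:plane}
Let $K$ be the closed convex hull of $\iota(\HH^2)$. As in \cite{tosic}, we begin with a Lipschitz quasi-inverse of $\iota$.

\begin{claim}\label{claim:inverse}
There are $g:K\to\HH^2$ and $\lambda\geq1$ such that $g\circ\iota$ is at a bounded distance from the identity and
\begin{equation}\label{eq:qi}
\lambda^{-1}d(x,y)-\lambda\leq d(g(x),g(y))\leq\lambda\,d(x,y)\qquad\text{for }x,y\in K .
\end{equation}
\end{claim}
\begin{proof}
Let $P$ be a maximal $1$-separated subset of $\HH^2$. By (G1) and (G2), there is $A$ such that every point of $K$ is within distance $A-1$ of a point of $\iota(P)$. View $\HH^2$ as the hyperboloid in $\mathbb R^{2,1}$, and let $g(x)$ be its intersection with the ray through
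\[
V(x)=\sum_{p\in P}\max\bigl(A-d(x,\iota(p)),0\bigr)\,p .
\]
As $x$ ranges over the intersection of $K$ with a unit ball, the points $p$ with non-zero coefficient form a set of uniformly bounded diameter, hence of uniformly bounded cardinality. After a Lorentz transformation they lie in a fixed compact set. The coefficients are $1$-Lipschitz, are at most $A$, and have sum at least $1$. So $g$ is locally Lipschitz with a uniform constant, and it is Lipschitz because $K$ is convex.

The point $g(x)$ lies in the convex hull of the points $p$ that contribute to $V(x)$, so $d(\iota(g(x)),x)$ is bounded on $K$. Since $\iota$ is a quasi-isometric embedding, this gives the lower bound in \eqref{eq:qi} for large $\lambda$. Taking $x=\iota(q)$, it also bounds $d(g(\iota(q)),q)$.
\end{proof}

Apply \S\ref{sec:balls} to this $g$, with $N=\HH^2$. As $f\circ\iota=g\circ\iota$, it remains to bound $D$ independently of $\Omega$. Choose $x$ with $u(x)=D$.

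\subsubsection*{The case $n\geq3$}
Let $L=\lambda^2$. If $D>D_0$, then $\overline B(x,L)\subseteq K$ by Proposition \ref{prop:deep}. Since $\HH^2$ is homeomorphic to $\mathbb R^2$, the Borsuk--Ulam theorem gives two antipodal points of the sphere $\partial B(x,L)$ with the same image under $g$. They are at distance $2\lambda^2$, which contradicts \eqref{eq:qi}. Hence $D\leq D_0$.

\subsubsection*{The case $M=\HH^2$}
One could quote \cite{markovic} here, but a direct argument is now short. If $x\in K$ and $y_1,y_2\in K$ make an angle of at least $\lambda^{-2}$ at $x$, then the distance from $x$ to $[y_1,y_2]$ is bounded in terms of $\lambda$. By \eqref{eq:qi} and (G1), there is then a point
\begin{equation}\label{eq:o}
o\in[g(y_1),g(y_2)]\quad\text{with}\quad d(o,g(x))\leq C=C(\lambda).
\end{equation}
Let $L=2\lambda(\lambda+2C+2)$, and suppose that $D>\max(D_0,2\lambda L)$. By Proposition \ref{prop:deep}, the disk $B=\overline B(x,L)$ lies in $K\cap\Omega$. In particular $f=g$ on $B$.

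Let $s$ be the signed distance to the perpendicular bisector of $[g(x),h(x)]$, with $s(g(x))=D/2$ and $s(h(x))=-D/2$. Put $F=s\circ g-D/2$. As $s$ is $1$-Lipschitz, on $B$ we have $|F|\leq\lambda L<D/2$ and $s\circ g-s\circ h\leq D$. Therefore
\[
\max(-s\circ h,0)\leq D/2-F\qquad\text{on }B .
\]
The function $\max(-s,0)$ is the distance to a half-plane, so the left side is subharmonic by (H1). It equals $D/2$ at $x$. The mean value inequality gives
\begin{equation}\label{eq:mean}
\int_{\partial B}F\,d\mu\leq0,
\end{equation}
where $\mu$ is the rotation-invariant probability measure on $\partial B$.

We claim that any two points $y_1,y_2$ of $Z=\{y\in\partial B:F(y)\leq\frac L{2\lambda}\}$ make an angle less than $\lambda^{-2}$ at $x$. Otherwise take $o$ as in \eqref{eq:o}, and let $\ell_i=d(o,g(y_i))$, so that $\ell_i\geq L/\lambda-\lambda-C$. The function $\sigma=\sinh s$ is linear in the hyperboloid model, so $\sigma''=\sigma$ along unit-speed geodesics. Since $0<\sigma(g(y_i))\leq\frac12e^{D/2+L/(2\lambda)}$, we get
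\begin{align*}
\sinh(D/2-C)\leq\sigma(o)&=\frac{\sigma(g(y_1))\sinh\ell_2+\sigma(g(y_2))\sinh\ell_1}{\sinh(\ell_1+\ell_2)}\\
&\leq\tfrac12\bigl(e^{-\ell_1}+e^{-\ell_2}\bigr)e^{D/2+L/(2\lambda)}\leq e^{D/2-C-2}.
\end{align*}
This is impossible because $D/2-C\geq1$, and the claim follows.

Hence $\mu(Z)\leq\frac1{\pi\lambda^2}<\frac1{3\lambda^2}$, and
\[
\int_{\partial B}F\,d\mu>\frac23\cdot\frac L{2\lambda}-\frac1{3\lambda^2}\cdot\lambda L=0,
\]
contradicting \eqref{eq:mean}. Thus $D\leq\max(D_0,2\lambda L)$, which completes the proof. \qed

\begin{remark}\label{rem:surfaces}
The only case of Conjecture \ref{conj} outside Theorem \ref{thm:plane} is that of a surface $M$ of variable curvature. There the boundary map of $\iota$ is a continuous injection between circles, so it is onto, and by the Morse lemma $\iota$ is a quasi-isometry. By \cite[Theorem 1.1]{bh}, every quasi-isometric map between pinched Hadamard manifolds is at a bounded distance from a harmonic map. Applying this to a quasi-inverse of $\iota$ gives the conjecture in this case too.
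\end{remark}

\end{document}
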